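# Sharpness of the depinning transition for the quenched Edwards–Wilkinson equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quenched Edwards–Wilkinson equation with Poisson obstacles has a single critical force, in every dimension. Below this force the interface is pinned. Above it the interface moves almost surely with a deterministic positive velocity. This holds at every obstacle density in the Boolean model, and at all but countably many densities in the additive model with unbounded strengths. For every finite-range medium with all moments finite, we also prove that a positive velocity exists at large force, with an algebraic rate of convergence.

## 1. Introduction

The quenched Edwards–Wilkinson equation
$$u_t=\Delta u-f(x,u)+F,\qquad x\in\mathbb R^d, \tag{1}$$
describes an elastic interface driven by a force $F>0$ through random obstacles $f\ge0$. The physical theory of depinning [NF] presupposes one critical force, separating pinning from motion at a positive velocity. The following was known rigorously.

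* Dirr, Dondl and Scheutzow [DDS] proved pinning at small $F$ for Poisson obstacles, in every dimension.
* For $d=1$ and obstacles at lattice points with exponential tails, Coville, Dirr and Luckhaus [CDL] excluded pinning at large $F$. Dondl and Scheutzow [DS1] showed that the expected height then grows linearly. They asked whether $\liminf u/t>0$ almost surely, what happens for $d\ge2$, and whether there is an intermediate phase with neither pinning nor positive speed.
* In [DS2] they extended the bound in expectation to a spatially discrete equation in every dimension, and listed all three questions as open. They also showed that long-range dependence can produce an intermediate phase.
* Bodineau and Teixeira [BT] posed the sharpness question for (1). For fully discrete dynamics they proved a static criterion for positive speed. They verified it up to the threshold for one Lipschitz model in the plane.
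* Periodic media are treated in [DY]. For the related forced mean curvature flow, Fischer and Ingmanns [FI1, FI2] proved homogenization under a minimum speed hypothesis, which they verified for dilute obstacles in the plane. A recent survey is [FI2, §2].

To my knowledge, neither sharpness nor the existence of a velocity was known for (1) with Poisson or independent obstacles, in any dimension.

### Setting

A *medium* is a random locally Lipschitz function $f:\mathbb R^{d+1}\to[0,\infty)$ with the following properties.

* **(H1)** Its law is invariant under translations by $\mathbb Z^{d+1}$.
* **(H2)** Its restrictions to sets at distance at least $R_0$ are independent.
* **(H3)** Its supremum and Lipschitz constant on $[0,1]^{d+1}$ have finite moments of all orders.

Put $m(x)=\mathbb E\int_0^1f(x,y)\,dy$ and $\bar f=\int_{[0,1]^d}m$.

As in [DDS, DS1], the initial plane carries no obstacles. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. The *interface of slope $p$* solves (1) with $u(x,0)=p\cdot x$ and with $f(x,y)$ replaced by $\chi(y-p\cdot x)f(x,y)$. It is *flat* if $p=0$. We call it

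* *pinned* if almost surely $\sup_tu(\cdot,t)$ is locally bounded;
* *ballistic* if almost surely $u(x,t)/t\to v$ locally uniformly, for a deterministic $v>0$.

Let $F_c$ be the supremum of the forces at which the flat interface is pinned.

Let $\phi\ge0$ be a Lipschitz, compactly supported, radially nonincreasing function on $\mathbb R^{d+1}$ with $\phi(0)=1$. Let $s_k>0$ be i.i.d. strengths with all moments finite. We consider three Poisson media of intensity $\lambda>0$.

* **Boolean:** $f=\max_ks_k\phi(\cdot-z_k)$, where $(z_k)$ is Poisson in $\mathbb R^{d+1}$ and the strengths are bounded.
* **Additive:** $f=\sum_ks_k\phi(\cdot-z_k)$, where $(z_k)$ is Poisson in $\mathbb R^{d+1}$.
* **Columnar:** the same sum, where $(z_k)$ is Poisson on $\mathbb Z^d\times\mathbb R$ and the support of $\phi$ has radius less than $1/2$.

### Results

**Theorem 1 (sharpness).** *In these media $0<F_c<\infty$. The flat interface is pinned for all $F<F_c$ and ballistic for all $F>F_c$ in each of the following cases:*

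1. *the Boolean medium, for every $d$ and every $\lambda$;*
2. *the additive medium, for every $d$ and all but countably many $\lambda$;*
3. *the columnar medium, for $d=1$ and every $\lambda$.*

*At every $\lambda$, the flat interface in the additive medium is ballistic for $F>F_c(\lambda+)$.*

**Theorem 2 (general media).** *For every medium and every $d$ there is $F^*$ such that:*

1. *$\bar f\le F_c\le F^*<\infty$.*
2. *If $F>F^*$, the interface of every slope $p$ is ballistic. Its velocity $v=v(F,p)>0$ satisfies*
$$\mathbb P\big(|u(0,t)-vt|>t^{0.97}\big)=O(t^{-A})\quad\text{for every }A.$$
3. *If $f$ bends itself in the sense of Section 5 and $F<F^*$, the interface of some slope is pinned. This applies to the columnar medium in every dimension.*

Parts 1 and 2 of Theorem 2 cover the exact model of [DS1], for which $\chi$ can be chosen to have no effect. They answer its first two questions. Theorem 1 answers the third for Poisson obstacles. We do not prove sharpness for obstacles placed exactly at lattice points, and we say nothing about $F=F_c$.

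### Outline

Steep interfaces feel only the mean obstacle force $\bar f$. For $F>\bar f$ this gives an averaged gradient bound for any surface that blocks the motion (Section 3). Such a surface is nearly affine at some scale. An entropy count then gives a dichotomy: either blocking surfaces are very rare, or blocking surfaces in arbitrarily thin slabs are very likely (Section 4).

In the second case we bend the slabs into bowls and glue them into a global supersolution (Section 5). In the first case we prove positive speed (Section 6) and then the existence of the velocity (Section 7).

Several ingredients come from elsewhere. Gluing along a Lipschitz percolation surface is from [DDS], and the use of a static criterion is from [BT]. Bending is an approximate form of the statistical tilt symmetry used in physics. The flatness step is quantitative differentiation in the spirit of [Do]. The martingale in Section 7 follows the idea of [K] and [AC].

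## 2. Preliminaries

Events indexed by $n$ hold *with overwhelming probability* (w.o.p.) if they fail with probability $O(n^{-A})$ for every $A$. The letter $r$ always denotes a power of two. The *cell* of a site $z\in\mathbb Z^{d+1}$ is $z+[0,1)^{d+1}$. Let $\xi\in C^2$ be a periodic solution of $\Delta\xi=m-\bar f$.

A *stationary supersolution* is a continuous $w$ with $\Delta w\le f(x,w)-F$ in the viscosity sense. This class is closed under finite minima. A *barrier* is a $C^2$ function with
$$-F\le\Delta w\le f(x,w)-F.$$
Events asserting the existence of such functions are analytic sets, hence measurable after completion.

Suppose $S\in C^2$, $\Delta S\ge-F$, and $S-p\cdot x$ is bounded. For a ball $B$, let $u_{S,B}$ solve
$$u_t=\Delta u-\chi(u-S)f(x,u)+F \tag{2}$$
in $B$, with initial and boundary data $S$. Since $S$ is a subsolution, $u_{S,B}$ is nondecreasing in $t$ and in $B$. Its limit $u_S$ as $B\uparrow\mathbb R^d$ solves (2), is nondecreasing in $S$, and satisfies
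$$S\le u_S\le p\cdot x+\sup(S-p\cdot x)+Ft.$$
The interface of slope $p$ is $u_{p\cdot x}$. It is the unique solution with these bounds, because the local Lipschitz constant of $f$ grows sublinearly (Lemma 3).

We use three consequences of comparison.

* Solutions of (2) are supersolutions of (1). A supersolution of (1) lying above $S+1$ is a supersolution of (2).
* Suppose that almost surely there is a stationary supersolution on $\mathbb R^d$ above $p\cdot x-H$, with $H$ deterministic. By (H1) this then holds for every $H\in\mathbb R$. In particular the interface of slope $p$ is pinned.
* For affine $g$ and $B$ of radius $r$, the limit $w_{g,B}=\lim_{t\to\infty}u_{g,B}$ is a barrier with $g\le w_{g,B}\le g+Fr^2$.

Other ways of clearing a bounded layer at the initial plane give solutions between $u_{p\cdot x-1}$ and some $u_{p\cdot x+n}$. The choice of $\chi$ is therefore immaterial.

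For $M\ge1$, call a box (a product of intervals) *$M$-regular* if on it $f\le M$, $\operatorname{Lip}f\le M$, and
$$\Big|\int_y^{y'}(f(x,s)-m(x))\,ds\Big|\le M\sqrt{1+|y'-y|}.$$

**Lemma 3.** *For every $\theta>0$, the box $[-n,n]^{d+1}$ is $n^\theta$-regular w.o.p.*

*Proof.* By (H3), the first two bounds hold w.o.p. with $M=n^{\theta/2}$. For integers $y<y'$, the integral is a sum of $y'-y$ centered, finitely dependent variables. Rosenthal's inequality gives, for every $k$,
$$\Big\|\int_y^{y'}(f(x,s)-m(x))\,ds\Big\|_{L^k(\mathbb P)}\le C_k\sqrt{y'-y}. \tag{3}$$
A union bound gives the third bound with $M=n^{\theta/2}$, for integers $y,y'$ and $x\in n^{-1}\mathbb Z^d$. The first two bounds extend it to all points, at the cost of a constant factor. ∎

We need the elementary count
$$\#\{a\in\mathbb Z^n:|a|_1\le Hn\}\le(CH)^n\qquad(H\ge1). \tag{4}$$
The next lemma is a lattice animal bound in the style of [CGGK]. Connectedness refers to $\ell^\infty$ adjacency.

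**Lemma 4.** *Let $E_r(z)$, $z\in\mathbb Z^D$, be events with $\sup_z\mathbb P(E_r(z))=O(r^{-A})$ for every $A$. Suppose that for some $k$ and each $r$, the events at sites pairwise more than $kr^k$ apart are jointly independent. Let $\mathsf r(z)$ be the largest $r$ for which $E_r(z)$ occurs, or $1$ if there is none.*

*For each $a\ge1$ there is $C$ such that, w.o.p. in $n$ and uniformly in $z_0$, every finite connected $\Gamma\ni z_0$ with $|\Gamma|\ge n$ satisfies*
$$\sum_{z\in\Gamma}\mathsf r(z)^a\le C|\Gamma|.$$

*Proof.* Fix $N=|\Gamma|$ and put $H_r=r^{a+kD+1}$. W.o.p. in $N$, no $E_r(z)$ with $H_r>\sqrt N$ and $|z-z_0|_\infty\le N$ occurs.

Let $H_r\le\sqrt N$ and $j=\lceil N/H_r\rceil$. Suppose $E_r$ occurs at $j$ sites of $\Gamma$ that are pairwise more than $kr^k$ apart. Order them along a tour of a spanning tree, starting from $z_0$. Their increments have total $\ell^1$ length at most $2DN$. By (4), the probability that such a sequence exists is at most
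$$\big((CH_r)^D\sup_z\mathbb P(E_r(z))\big)^j.$$
This is at most $e^{-\sqrt N}$ once $r$ exceeds a constant $r_1$.

Outside these events, $E_r$ occurs at no more than $Cr^{kD}N/H_r$ sites of $\Gamma$ for each $r>r_1$. The sum is then at most $r_1^aN+CN\sum_rr^{-1}$. Finally, sum the failure probabilities over $N\ge n$. ∎

**Lemma 5.** *If $F<\bar f$, the flat interface is pinned.*

*Proof.* Let $2\eta=\bar f-F$ and
$$Z(x)=\sup_{s\ge0}\int_0^s\big(m(x)-\eta-\chi(y)f(x,y)\big)dy.$$
By (3), $\sup_x\mathbb EZ(x)<\infty$. The function $U=u_{0,B}(\cdot,t)$ evolves by a gradient flow from zero energy. Hence
$$0\ge\int_B\Big(\tfrac12|\nabla U|^2+\int_0^U(\chi f-F)\,dy\Big)\ge\int_B\Big(\tfrac12|\nabla U|^2+U\Delta\xi+\eta U-Z\Big).$$
Integrating by parts gives $\eta\int_BU\le\int_B(Z+\frac12|\nabla\xi|^2)$. Thus $\mathbb E\int_{B_r}w_{0,B_r}\le Cr^d$.

Monotonicity in the ball and (H1) give $\mathbb E\int_{[0,1]^d}w_{0,B_{r/2}}\le C$. So $\sup_Bw_{0,B}$ is almost surely locally integrable. Since $\Delta w_{0,B}\ge-F$, the mean value inequality makes it locally bounded. It dominates $u_0$. ∎

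## 3. A gradient bound for blocking surfaces

**Lemma 6 (averaging).** *Let the graph of $w\in C^1(B_{a+1}(x_*))$ lie in an $M$-regular box. Suppose $|\nabla w-q|\le M$, where $|q|\ge M^3$. Then every $\zeta\in W^{1,1}(\mathbb R^d)$ supported in $\bar B_a(x_*)$ satisfies*
$$\Big|\int\zeta(x)\big(f(x,w(x))-m(x)\big)dx\Big|\le CM|q|^{-1/3}\|\zeta\|_{W^{1,1}}.$$

*Proof.* Put $e=q/|q|$, $\sigma=|q|^{-1/3}$ and $G(x)=f(x,w(x))-m(x)$. Fix $x\in B_a(x_*)$ and let $y(t)=w(x+te)$, so that $y'=|q|+O(M)$. Then
$$|q|\int_0^\sigma\big(f(x,y(t))-m(x)\big)dt=\int_{y(0)}^{y(\sigma)}\big(f(x,y)-m(x)\big)dy+O(\sigma M^2)=O(M|q|^{1/3}).$$
The integrand on the left differs from $G(x+te)$ by $O(M\sigma)$. Therefore
$$\sigma^{-1}\int_0^\sigma G(x+te)\,dt=O(M\sigma).$$
For $t\le\sigma$, moving the translation onto $\zeta$ gives
$$\Big|\int\zeta(x)\big(G(x+te)-G(x)\big)dx\Big|\le CM\sigma\|\nabla\zeta\|_1.$$
Average over $t\in[0,\sigma]$ and combine the last two bounds. ∎

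For the rest of this section fix $\varepsilon\in(0,1]$, put $\eta=\varepsilon/(8d)$, and assume $F\ge\bar f+\varepsilon$. Constants depend on $\varepsilon$ but **not on $F$**.

**Lemma 7 (contact).** *Let $\rho\ge C$, and let $w$ be a barrier on $B_{4\rho}(x_*)$ whose graph lies in an $M$-regular box. Suppose that on this ball*
$$w(x)\ge w(x_*)+q\cdot(x-x_*)-\eta|x-x_*|^2.$$
*Then $|q|\le CM^3$, and $|\nabla w(x)-q|\le CM|x-x_*|$ on $B_\rho(x_*)$.*

*Proof.* Let $h\ge0$ be the difference of the two sides. Since $\Delta w(x_*)\ge-2d\eta$, we have $F\le M+1$. Hence $|\Delta h|\le CM$. As $h(x_*)=0$, Harnack's inequality gives $h\le CMs^2$ on $B_{2s}(x_*)$ for $s\le\rho$. The interior gradient estimate gives the second claim.

Choose $a$ with $3\varepsilon a^2/(8d)\ge1+2\|\xi\|_\infty$. Let $\zeta\ge0$ be the Green function of $B_a(x_*)$ with pole $x_*$. Then $\zeta\in W^{1,1}$ and $\int\zeta=a^2/(2d)$. Moreover,
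$$-\eta a^2\le\operatorname*{avg}_{\partial B_a(x_*)}w-w(x_*)=\int\zeta\Delta w\le\int\zeta\,(f(x,w)-m)+2\|\xi\|_\infty-\frac{\varepsilon a^2}{2d}.$$
Thus $\int\zeta\,(f(x,w)-m)\ge1$. Lemma 6, applied with a constant multiple of $M$, forces $|q|\le CM^3$. ∎

An *$r$-trap at $x_0$* is a barrier on $\bar B_r(x_0)$ with
$$-r^{4/3}\le w-w(x_0)\le r^3.$$
It is *based* at the site whose cell contains $(x_0,w(x_0))$. A site $z$ is *$r$-good* if $z+[-2r^3,2r^3]^{d+1}$ is $r^{1/20}$-regular.

Call a force $F>\bar f$ **free** if, w.o.p. in $r$, no $r$-trap is based at $0$. Define
$$F^*=\inf\{F>\bar f:F\text{ is free}\}.$$

**Lemma 8.** *For $r\ge r_0$, every $r$-trap at $x_0$ that is based at an $r$-good site satisfies $|\nabla w|\le r^{1/4}$ on $B_{r/2}(x_0)$.*

*Proof.* Let $M=r^{1/20}$. Take $x_1\in B_{r/2}(x_0)$ with $w(x_1)\le w(x_0)+r^{4/3}$. Let $x_*$ minimize $w+\eta|x-x_1|^2$ over $\bar B_r(x_0)$. Then $\eta|x_*-x_1|^2\le2r^{4/3}$.

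So Lemma 7 applies with $\rho=r/20$ and $q=2\eta(x_1-x_*)$. It gives $|x_1-x_*|\le CM^3$, and then $|\nabla w(x_1)|\le CM^4\le r^{1/4}$.

Since $r^{5/4}<r^{4/3}$, integration along rays from $x_0$ shows that $w$ never reaches $w(x_0)+r^{4/3}$ in $B_{r/2}(x_0)$. The bound therefore holds at every $x_1$ in this ball. ∎

**Proposition 9.** *Let $L$ be the largest power of two below $r/(8\sqrt d)$, and let $Q=[0,L)^d$. There is $K=K(\varepsilon)\ge1$ such that, w.o.p., every $r$-trap based at $0$ satisfies*
$$\operatorname*{avg}_Q\big(|\nabla w|+f(x,w)\big)^{d+1}\le K^{d+1}. \tag{5}$$

*Proof.* Let $E_r(z)$ be the event that $z$ is not $r$-good. Lemma 4 applies by Lemma 3. W.o.p. the site $0$ is $r$-good, and then $|\nabla w|\le r^{1/4}$ on $B_{r/2}(x_0)$.

Let $x\in Q$, and let the cell of $z$ contain $(x,w(x))$. We claim that
$$|\nabla w(x)|+f(x,w(x))\le C\,\mathsf r(z). \tag{6}$$
The bound on $f$ holds because $z$ is $2\mathsf r(z)$-good. The gradient bound is immediate if $\mathsf r(z)\ge r/4$. Otherwise, apply Lemma 8 at $x$ with the radii $\rho=r/4,r/8,\dots$, for as long as $\rho>\max(\mathsf r(z),r_0)$. At each stage the previous one gives $|\nabla w|\le(4\rho)^{1/4}$ on $B_\rho(x)$, so $w$ is a $\rho$-trap at $x$ if $r_0$ is large. The last stage proves (6).

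Let $\Gamma$ be the set of sites whose cells meet the graph of $w$ over $Q$. It is connected, contains $0$, and has at least $L^d$ elements. For each unit cube $i$ of $Q$, let
$$a_i=1+\sup_i\big(|\nabla w|+f(x,w)\big).$$
Then $|\Gamma|\le C\sum a_i$. By (6) and Lemma 4, w.o.p.
$$\sum_ia_i^{d+1}\le C\sum_{z\in\Gamma}\mathsf r(z)^{d+1}\le C|\Gamma|\le C\sum_ia_i.$$
Hölder's inequality now gives $\sum a_i^{d+1}\le CL^d$. ∎

**Corollary 10.** $F^*<\infty$.

*Proof.* Take $\varepsilon=1$. Choose $\zeta\in C_c^1(\operatorname{int}Q)$ with $0\le\zeta\le1$, $|\nabla\zeta|\le1$ and $\int\zeta\ge|Q|/2$. A barrier satisfying (5) has
$$F|Q|/2\le\int\big(\zeta f(x,w)+\nabla\zeta\cdot\nabla w\big)\le K|Q|.$$
So every $F>\max(2K,\bar f+1)$ is free. ∎

## 4. The dichotomy

For affine $g$ and $i\in\mathbb Z^d$, let $\mathcal S(i,g,h,\ell)$ be the event that some stationary supersolution on $B_\ell(i)$, continuous on the closure, satisfies $g\le w\le g+h$. This event depends only on $f$ in that slab.

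**Proposition 11.** *Suppose $F>\bar f$ is not free. Then there is $K'$ with the following property. For all $\beta,\delta\in(0,1)$ and $h_0>0$, there are $h\ge h_0$ and an affine $g$ with $|\nabla g|\le K'$ such that*
$$\mathbb P\big(\mathcal S(0,g,h,h/\beta)\big)>1-\delta.$$

*Proof.* Take $K'=3K$, with $K$ from Proposition 9. Suppose the conclusion fails for some $\beta,\delta,h_0$. We show that $F$ is free. It suffices to bound the probability that a trap based at $0$ satisfies (5). Let $\gamma>0$ be small, to be fixed in Step 3.

**Step 1: at some scale, half of the surface is flat.** There is an integer $k=k(K,\gamma)$ with the following property. Suppose that a function $\varphi$ on the unit cube has mean gradient $q$ and satisfies:

* $\int|\nabla\varphi|^{d+1}\le4K^{d+1}$;
* the averages of $\nabla\varphi$ over the dyadic subcubes of side $2^{-k}$ have mean square distance at most $4K^2/k$ from $q$.

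Then $\operatorname{osc}(\varphi-q\cdot x)\le\gamma$. Indeed, along counterexamples with $k\to\infty$, the fields $\nabla\varphi-q$ would tend weakly to zero in $L^{d+1}$. This contradicts the compactness of the embedding $W^{1,d+1}\subset C^0$.

Fix a power of two $\ell_0$ with $\gamma\ell_0\ge h_0+R_0+\sqrt d$. Put $\ell_j=2^{jk}\ell_0$ for $0\le j\le k$, and assume $L\ge\ell_k$. Let $q_j$ be the function obtained by averaging $\nabla w$ over the dyadic cubes of side $\ell_j$. Orthogonality and (5) give
$$\sum_{j=1}^k\operatorname*{avg}_Q|q_{j-1}-q_j|^2\le K^2.$$
Choose $j$ whose term is at most $K^2/k$, and write $\ell=\ell_j$ and $n=(L/\ell)^d$. By Markov's inequality, at least half of the $n$ cubes $D$ of side $\ell$ satisfy both conditions above after rescaling. These cubes, which we call *flat*, have
$$\operatorname{osc}_D(w-q_D\cdot x)\le\gamma\ell,\qquad|q_D|\le2K.$$

**Step 2: counting.** Given $j$, record:

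* the set of flat cubes;
* their slopes $q_D$, rounded to $\gamma\mathbb Z^d$;
* the values of $w$ at the centers of all $n$ cubes, rounded to $\gamma\ell\mathbb Z$.

Morrey's inequality and (5) give $\sum_D\operatorname{osc}_Dw\le CK\ell n$. List the cubes along a path of adjacent cubes, starting with the corner cube at $0$. That cube contains a point where $w\in[0,1)$. In units of $\gamma\ell$, the first recorded height and the subsequent increments have total size at most $CKn/\gamma$. By (4), there are at most $(CK/\gamma)^{(d+1)n}$ records.

For each flat cube, the record determines an affine $g_D$ with $|\nabla g_D|\le3K$ and
$$g_D\le w\le g_D+h\quad\text{on }D,\qquad h=C_d\gamma\ell\ge h_0.$$

**Step 3: the probability of a record.** If $\gamma$ is small compared with $\beta$, each flat cube contains at least $c(\beta/\gamma)^d$ balls of radius $h/\beta$ with integer centers. They can be chosen at distance at least $R_0$ from each other and from $\partial D$.

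The event $\mathcal S(i,g_D,h,h/\beta)$ occurs for each of these balls. For a fixed record these events are independent, and each has probability at most $1-\delta$. The total probability for the given $j$ is therefore at most
$$\exp\Big(n\big[(d+1)\log(CK/\gamma)-\tfrac12c\,\delta(\beta/\gamma)^d\big]\Big).$$
Fix $\gamma$ so small that the bracket is at most $-1$. Summing over $j$ gives the bound $k\exp(-(L/\ell_k)^d)$. Since $k$ and $\ell_k$ do not depend on $r$, the force $F$ is free. ∎

## 5. Pinning below $F^*$

Say that a medium $f'$ **bends** $f$ if for every $\varepsilon>0$ there is $\beta_0>0$ with the following property. For every $\psi\in C_c^\infty(\mathbb R^d)$ with $|\nabla\psi|,|\Delta\psi|\le\beta_0$, there are $\tilde\psi\in C^2$ with $|\tilde\psi-\psi|\le1$ and a coupling of the two media such that
$$f'(x,y+\tilde\psi(x))\ge f(x,y)+\Delta\tilde\psi(x)-\varepsilon\quad\text{for all }x,y.$$
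If $w$ is a stationary supersolution for $(f,F)$, then $w+\tilde\psi$ is one for $(f',F-\varepsilon)$.

We use two published results.

* If the sites of $\mathbb Z^{d+1}$ are open independently with probability close enough to $1$, then almost surely there is $J:\mathbb Z^d\to\{1,2,\dots\}$ such that every $(i,J(i))$ is open and $|J(i)-J(i')|\le|i-i'|_1$ [DDGHS].
* A site percolation with a given finite range of dependence dominates independent percolation of any prescribed density below $1$, provided all its marginals are close enough to $1$ [LSS].

**Proposition 12.** *Suppose that $f'$ bends $f$, and that $\bar f\le F<F^*$ for the medium $f$.*

1. *There are deterministic $p,H$ such that almost surely $(f',F)$ has a stationary supersolution $W\ge p\cdot x-H$ on $\mathbb R^d$.*
2. *Suppose also that the law of $f'$ is invariant under $O(d)$ acting on $x$. Then there is a deterministic $R$ such that almost surely $(f',F)$ has a nonnegative stationary supersolution of at most linear growth on $\{|x|>R\}$.*

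*Proof.* Choose $\varepsilon>0$ with $F+\varepsilon<F^*$. The force $F+\varepsilon$ is not free. Apply Proposition 11 to it, with $\beta,\delta$ small and $h_0\ge4+R_0(1+K')$. Write $p=\nabla g$ and $\ell=h/\beta$.

Fix $\zeta\in C_c^\infty$ equal to $|x|^2$ on $\bar B_1$, and put $\psi(x)=20dh\,\zeta(x/\ell)$. Then $|\nabla\psi|,|\Delta\psi|\le C_d\beta\le\beta_0$ if $\beta$ is small.

*Part 1.* Let $c(x)=p\cdot x$ and $x_i=\lfloor\ell/(4\sqrt d)\rfloor\,i$ for $i\in\mathbb Z^d$. Call $(i,j)$ open if $(f',F)$ has a stationary supersolution $w$ on $\bar B_\ell(x_i)$ with
$$|w(x)-c(x)-jh-\psi(x-x_i)|\le2h. \tag{7}$$
Bending and an integer translation show that this has probability at least $1-\delta$, even with $h+2$ in place of $2h$.

Since $c$ is $K'$-Lipschitz and $h\ge R_0(1+K')$, the range of dependence of this percolation is bounded in terms of $d$ alone. So for small $\delta=\delta(d)$, a function $J$ as above exists almost surely. Let $w_i$ be a supersolution for the open site $(i,J(i))$, and put
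$$W(x)=\min\{w_i(x):|x-x_i|\le\ell\}.$$

Suppose $|x-x_i|=\ell$. Choose $i'$ with $|x-x_{i'}|\le\ell/8$. Then $|i-i'|_1\le9d$, and (7) gives
$$w_i(x)-w_{i'}(x)\ge\Big(20d-\frac{20d}{64}-9d-4\Big)h>0.$$
So no $w_i$ attains the minimum on the boundary of its ball. Locally, $W$ is therefore a finite minimum of supersolutions. It satisfies $W\ge c-h$ and grows at most linearly.

*Part 2.* Use $c(x)=|p||x|$ instead. When $|x_i|$ is large, $c$ differs by at most $1$ on $B_\ell(x_i)$ from a linear function whose slope has length $|p|$. By $O(d)$-invariance, (7) again has probability at least $1-\delta$. Declare all sites in the remaining finitely many columns open. The same construction gives $W\ge-h$ outside a fixed ball. By (H1) we may take $W\ge0$. ∎

### Bending the Poisson media

The map $(x,y)\mapsto(x,y+\psi(x))$ preserves each of our Poisson processes. We couple the media by applying it to the obstacle centers $z_k=(x_k,y_k)$, keeping the strengths.

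*Boolean.* Take $f'$ with the law of $f$, and $\tilde\psi=\psi$. On the support of an obstacle we have $|\psi(x)-\psi(x_k)|\le C\beta_0$. Each term of the maximum, and hence the maximum, changes by at most $C\beta_0$. So this medium bends itself.

*Columnar.* Take a smooth periodic partition of unity $\zeta(\cdot-i)$ with $\zeta=1$ on the horizontal projection of $\operatorname{supp}\phi$. Put $\tilde\psi=\sum_i\psi(i)\zeta(\cdot-i)$. Then $|\tilde\psi-\psi|+|\Delta\tilde\psi|\le C\beta_0$ and $f'(x,y+\tilde\psi(x))=f(x,y)$. So this medium bends itself too.

Together with Lemma 5 and Proposition 12(1), this proves **Theorem 2(3)**.

*Additive.* For $a>1$, let $f'$ be the additive medium with shape $\phi(x/a,y/a^2)$, and take $\tilde\psi=\psi$. If $1+\beta_0\le a$ and $|e|\le\beta_0|x|$, then
$$\big|\big(x/a,\,(y+e)/a^2\big)\big|\le|(x,y)|.$$
Since $\phi$ is radially nonincreasing, $f'(x,y+\psi(x))\ge f(x,y)$ term by term. So $f'$ bends $f$.

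The change of variables $W\mapsto a^{-2}W(a\,\cdot)$ preserves $F$. It turns stationary supersolutions for $f'$ into stationary supersolutions for the original shape at intensity $a^{d+2}\lambda$.

### Proof of Theorem 1, given Theorem 2

Let $\bar f\le F<F^*$, and let $f'$ be as above. In all three cases of Theorem 1, the law of $f'$ is $O(d)$-invariant. Take $W$ and $R$ from Proposition 12(2), and put $R_1=R+1$. There is a deterministic $D$ such that, with positive probability, such a $W$ exists with $W\le D(1+|x|)$.

It remains to fill in the central ball. We find a deterministic $R_2>R_1$ and a deterministic $b\in C^2(\bar B_{R_2})$ such that:

* $b<0$ on $\partial B_{R_1}$, and $b>D(1+R_2)$ on $\partial B_{R_2}$;
* with positive probability, the obstacles in a bounded window make $b$ a stationary supersolution.

In the Boolean and additive cases take $b=\eta(|x|^2-R_1^2)-1$ with $R_2$ large. We need $f'\ge F+2d\eta$ on its graph. In the additive case it suffices to cover the graph with enough obstacles.

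In the Boolean case let $s^*$ be the essential supremum of the strengths. For forces above $s^*$, barriers satisfy $\Delta w\le-c<0$, which excludes large traps. Hence $F<F^*\le s^*$. Choose $\eta$ with $F+2d\eta<s^*$, and cover the graph finely with obstacles of strength close to $s^*$.

In the columnar case, where $d=1$, take $R_2=2R_1$ and $b=A(|x|-R_1)-Fx^2/2$ with $A$ large, smoothed in a tiny interval around $0$. Outside that interval $b''=-F$. Enough obstacles near $(0,b(0))$ make $b$ a supersolution inside it.

Now add to $f'$ the obstacles of an independent copy of the Poisson process, restricted to the window. With positive probability, the function
$$\begin{cases}b,&|x|\le R_1,\\ \min(b,W),&R_1\le|x|\le R_2,\\ W,&|x|\ge R_2\end{cases}$$
is a stationary supersolution on $\mathbb R^d$ with a deterministic lower bound.

Doubling the intensity in a bounded window gives an equivalent law. So such a supersolution exists with positive probability in $f'$ itself. Its existence is invariant under horizontal integer translations, which act ergodically by (H2). It therefore exists almost surely.

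Lemma 5 covers $F<\bar f$. We conclude that $F^*\le F_c$ in cases 1 and 3, and that $F^*(\lambda)\le F_c(a^{d+2}\lambda)$ for all $a>1$ in case 2. The function $F_c(\lambda)$ is nondecreasing, so it has at most countably many discontinuities. Since $\bar f>0$, Theorem 1 now follows from Theorem 2. ∎

## 6. Positive speed above $F^*$

From now on fix $F>F^*$, a free force $F_0<F$, and a slope $p$. Write $u=u_{p\cdot x}$ and $\nu=2d+4$. Traps are taken at the force $F_0$.

**Lemma 13 (escape).** *There is $r_0$ such that the following holds for $r\ge r_0$, every ball $B=B_r(x_0)$ and every affine $g$. Assume that:*

* *the region $\{x\in\bar B,\ g\le y\le g+Fr^2\}$ lies in an $r^{1/20}$-regular box;*
* *no $r$-trap at $x_0$ has $0\le w(x_0)-g(x_0)\le3$.*

*Let $U$ be a supersolution of (1), nondecreasing in time, with $U(\cdot,t)\ge g+1$ on $\bar B$. Then $U(x_0,t+r^\nu)\ge g(x_0)+3$.*

*Proof.* Let $w$ be the barrier $w_{g,B}$ for the force $F_0$. Suppose $w(x_0)\le g(x_0)+3$. Then $w-g+\eta|x-x_0|^2$ has its minimum within a bounded distance of $x_0$, and Lemma 7 gives $|\nabla g|\le Cr^{3/20}$. Since $g\le w\le g+Fr^2$, the function $w$ is then an $r$-trap at $x_0$, which is excluded. Hence $w(x_0)>g(x_0)+3$.

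Let $V=u_{g,B}$ for the force $F$. We have $V_t\ge0$ and $\int_0^\infty\!\int_BV_t\le Cr^{d+2}$. So $\|V_t(\cdot,s)\|_1\le Cr^{-d-1}$ for some $s\le r^{2d+3}$.

The time difference quotients of $V$ are nonnegative, vanish on $\partial B$, and satisfy $z_t\le\Delta z+rz$. Comparison with the heat kernel gives, at time $s'=s+1/r$,
$$\|V_t(\cdot,s')\|_\infty\le Cr^{d/2}r^{-d-1}\le F-F_0.$$
Thus $V(\cdot,s')$ is a time-independent supersolution of (2), with $S=g$, for the force $F_0$. It follows that $V(\cdot,s')\ge w$. Finally, $U(\cdot,t+s')\ge V(\cdot,s')$ by comparison. ∎

**Proposition 14.** *There is $C$ such that, w.o.p. in $n$, we have $u(x,Cn)\ge p\cdot x+n$ on $[0,1)^d$.*

*Proof.* Let $\tau(i,n)$ be the first time at which $u\ge p\cdot x+n$ on $i+[0,1)^d$. Then $\tau(i,0)=0$.

For $z=(i,n)$, let $E_r(z)$ be the event that some site within distance $C_p$ of $(i,p\cdot i+n)$ is either not $r$-good or the base of an $r$-trap. Here $C_p$ is a large constant. Since $F_0$ is free, Lemma 4 applies.

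Let $\rho(z)$ be the least power of two exceeding both $\mathsf r(z)$ and a large constant. Lemma 13 with $g=p\cdot x+n-1$ gives
$$\tau(i,n+1)\le\rho(z)^\nu+\max_{|i'-i|\le2\rho(z)}\tau(i',n).$$
Following the maximizers backwards, we obtain sites $z_{n-1}=(0,n-1),\dots,z_0$, one on each level, with $\tau(0,n)\le\sum_k\rho(z_k)^\nu$.

Join consecutive sites by shortest lattice paths. The resulting connected set $\Gamma$ has $n\le|\Gamma|\le C\sum_k\rho(z_k)$. By Lemma 4, w.o.p.
$$\sum_k\rho(z_k)^\nu\le C\sum_k\rho(z_k).$$
Hölder's inequality gives $\sum_k\rho(z_k)^\nu\le Cn$. ∎

By Borel–Cantelli, $\liminf u(0,t)/t>0$ almost surely. This already excludes an intermediate phase in Theorem 1. With Lemma 5 and Corollary 10 it also proves **Theorem 2(1)**.

## 7. Existence of the velocity

Let $L$ now denote a large time, and set
$$R=L^3,\qquad\Lambda=L^{0.44},\qquad N=\lceil L^{0.1}\rceil,\qquad T=L/N.$$
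Fix a small $\kappa=\kappa(d)>0$. Choose $r\in[L^\kappa,2L^\kappa)$ and put $M=r^{1/20}$. We write $X\lesssim Y$ if $X\le L^{C\kappa}Y$ for large $L$, with $C$ depending only on $d$.

Let $\mathcal G$ be the event that $[-L^6,L^6]^{d+1}$ is $M$-regular and that no $r$-trap is based in it. It holds w.o.p.

Let $\mathcal A$ be the class of $S\in C^2$ such that $S-p\cdot x$ has compact support and
$$0\le S-p\cdot x\le(F+1)L,\qquad|\nabla S|\le5\Lambda,\qquad\Delta S\ge-F.$$
For $S\in\mathcal A$ and $t\le2L$ we have $|u_S-p\cdot x|\le CL$.

**Local comparison.** Let $t_1\le2L$. Suppose that $y\le L^2$ on $B_R(x_0)\times[0,t_1]$, that $y(\cdot,0)\le0$, and that $y_t\le\Delta y+Ly$ wherever $y>0$. Then $y(x_0,t_1)\le1$. To see this, compare $y$ with
$$L^2e^{-R/\sqrt d}e^{(L+2)t}\sum_{k=1}^d2\cosh(x_k-x_{0,k}).$$
On $\mathcal G$, this applies to each difference of a subsolution and a supersolution of (2) used below.

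Steps 1–3 are deterministic statements on $\mathcal G$.

### Step 1: regularity

*For $S\in\mathcal A$, $x,x'\in B_{9R}$ and $t,t'\le2L$,*
$$|u_S(x,t)-u_S(x,t')|\lesssim T+|t-t'|,\qquad|\nabla u(x,t)-\nabla u(x',t)|\lesssim1+|x-x'|. \tag{8}$$

Extend $z=u_S-e^{t\Delta}S$ by zero to $t<0$. Over $B_{10R}$ it is $O(L)$ and solves the heat equation with a source of size $O(M)$. Apply the interior $C^{1+\alpha,(1+\alpha)/2}$ estimate with $\alpha=1-\kappa$, on cylinders of radius comparable to $\sqrt L$. It gives
$$|\nabla z(x,t)-\nabla z(x',t)|\lesssim1+|x-x'|,\qquad|z(x,t)-z(x,t')|\lesssim1+|t-t'|.$$
Also $|e^{t\Delta}S-e^{t'\Delta}S|\le C\Lambda|t-t'|^{1/2}$ and $\Lambda^2\le T$. For $S=p\cdot x$ we have $e^{t\Delta}S=S$. This proves (8).

### Step 2: a gradient bound

*We have $|\nabla u|\le3\Lambda$ on $B_{7R}\times[0,L]$.*

Let $\varphi_\rho$ be a standard mollifier of radius $\rho=L^{0.43}$. For a unit vector $e$, put $z=\partial_e(u*\varphi_\rho)$. By (8), for $x\in B_{8R}$,
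$$|\partial_eu(x',t)-z(x,t)|\lesssim\rho\qquad\text{when }|x'-x|\le2\rho. \tag{9}$$

Suppose $z(x,t)\ge\Lambda$. Then $\partial_eu\ge\Lambda/2$ on $B_{2\rho}(x)$. Since $u\ge p\cdot x$ everywhere, $u$ lies at least $1$ above this plane on $B_\rho(x)$. The cutoff $\chi$ equals $1$ there, so at $(x,t)$
$$z_t-\Delta z=-\big(f(\cdot,u)-m\big)*\partial_e\varphi_\rho-\xi*\Delta\partial_e\varphi_\rho.$$
Split $\partial_e\varphi_\rho$ with a partition of unity at unit scale. The $W^{1,1}$ norms of the pieces sum to $O(1/\rho)$. By (8), Lemma 6 applies to each piece, with $L^{C\kappa}$ in place of $M$. Hence
$$|z_t-\Delta z|\lesssim\rho^{-1}\Lambda^{-1/3}+\rho^{-3}.$$
For small $\kappa$ this gives $z_t-\Delta z\le L^{-0.57}$ wherever $z\ge\Lambda$. Local comparison, applied to $z-\Lambda-L^{-0.57}t$, yields $z\le2\Lambda$ on $B_{7R}\times[0,L]$. Now use (9).

### Step 3: catching up

*Let $S,S'\in\mathcal A$, $T\le h\le L^{0.95}$ and $t+s\le L$. If $u_{S'}(\cdot,t)\ge S-h$ on $B_{2R}$, then*
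$$u_S(0,s)-u_{S'}(0,t+s)\lesssim h. \tag{10}$$

Fix $x_1\in B_R$ and put $P_a(x)=a-|x-x_1|^2/r^2$. Since $25\Lambda^2r^2\le T$, we have $P_a\le S-h$ everywhere when $a=S(x_1)-2h$. For all $a\le S(x_1)+2$, we have $P_a\le S-h$ outside $B_L(x_1)$.

Suppose that $u_{S'}\ge P_a$ on $B_{2L}(x_1)$ at some time at or after $t$, where $S(x_1)-2h\le a\le S(x_1)+1$. For $x_0\in B_L(x_1)$, let $g$ be the tangent plane of $P_a$ at $x_0$, lowered by $2$. Then $P_a\ge g+1$ on $\bar B_r(x_0)$. By Lemma 13, a time $r^\nu$ later we have $u_{S'}\ge P_{a+1}$ at $x_0$. This then holds on all of $B_{2L}(x_1)$.

After at most $3h$ such steps, $u_{S'}(\cdot,t+3hr^\nu)\ge S+1$ on $B_R$. From then on, $u_{S'}$ is a supersolution on $B_R$ of the equation for $u_S$. Local comparison gives
$$u_S(0,s)\le u_{S'}(0,t+s+3hr^\nu)+1.$$
Now (8) gives (10).

### Step 4: concentration

*Put $Y=u(0,L)$. Then $|Y-\mathbb EY|\le L^{0.96}$ w.o.p.*

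Let $\hat u=u_{p\cdot x,B_{3R}}$. Then $\hat u\le u$. On $\mathcal G$, local comparison gives $\hat u\ge u-1$ on $B_{2R}\times[0,L]$.

Fix a sequence that is dense in $\mathcal A$ for the uniform distance. For $0\le n\le N$, let $S_n$ be its first element $S$ with
$$S\ge\hat u(\cdot,nT)+T\ \text{ on }\bar B_{3R},\qquad S\le\hat u(\cdot,nT)+3T\ \text{ on }B_{2R}.$$
Put $S_n=\dagger$ if there is none.

On $\mathcal G$ such an element exists. Multiply $u(\cdot,nT)-p\cdot x+2T$ by a cutoff equal to $1$ on $B_{4R}$ and supported in $B_{6R}$. Mollify at radius $C\Lambda$ and add $p\cdot x$. By Step 2, the result lies in $\mathcal A$ if $C$ is large. On $\bar B_{3R}$ it differs from $u(\cdot,nT)+2T$ by $O(\Lambda^2)=o(T)$.

Define
$$\mathcal F_n=\sigma(S_0,\dots,S_n),\qquad Y_n=u_{S_n}(0,L-nT),\qquad\Theta_n(S)=\mathbb E\,u_S(0,L-nT).$$
Set $Y_n=\Theta_n(S_n)=0$ when $S_n=\dagger$.

Consider an atom of $\mathcal F_n$ on which $S_n=S\ne\dagger$. On this atom $\hat u\le S-T$ up to time $nT$. By uniqueness for the Dirichlet problem, the atom is determined by $f$ on $\{y\le S(x)-T\}$. The function $u_S$ is determined by $f$ on $\{y\ge S(x)\}$. These two sets are at distance at least $cT/\Lambda>R_0$. Therefore
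$$\mathbb E[Y_n\mid\mathcal F_n]=\Theta_n(S_n). \tag{11}$$

On $\mathcal G$ we have $u(\cdot,nT)\le S_n\le u(\cdot,nT)+3T$ on $B_{2R}$. Since $S_n\ge p\cdot x$, the function $u$ is a subsolution of the equation for $u_{S_n}$. Local comparison gives $Y\le Y_n+1$, and (10) gives $Y_n-Y\lesssim T$. All these variables are $O(L)$, and $\mathcal G$ holds w.o.p. So for every $k$,
$$\|Y-Y_n\|_{L^k(\mathbb P)}\lesssim T. \tag{12}$$

Next let $S,S'\in\mathcal A$ be deterministic, with $|S-S'|\le h$ on $B_{2R}$ and $h$ as in Step 3. Apply (10) in both directions with $t=0$, use (8), and take expectations. This gives
$$|\Theta_n(S)-\Theta_{n+1}(S')|\lesssim h.$$
On $\mathcal G$, (8) gives $|S_{n+1}-S_n|\lesssim T$ on $B_{2R}$. Hence
$$\|\Theta_{n+1}(S_{n+1})-\Theta_n(S_n)\|_{L^k(\mathbb P)}\lesssim T. \tag{13}$$

By (11)–(13), the martingale $X_n=\mathbb E[Y\mid\mathcal F_n]$ has increments of $L^k$ norm $\lesssim T$. We have $X_0=\mathbb EY$ because $S_0$ is deterministic. We have $\|Y-X_N\|_k\lesssim T$ because $Y_N$ is $\mathcal F_N$-measurable. Burkholder's inequality gives
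$$\|Y-\mathbb EY\|_k\lesssim\sqrt N\,T\le L^{0.95}$$
for every $k\ge2$. For small $\kappa$, Markov's inequality proves the claim.

### Step 5: approximate additivity

Let $\mu(t)=\mathbb Eu(0,t)$. For integers $n$, the function $u_{p\cdot x+n}$ has the law of $u+n$.

For $i\in\mathbb Z^d$, the variable $u(i,L)$ has the law of $u_{p\cdot x+p\cdot i}(0,L)$. By monotonicity in $S$, the variable $u(i,L)-p\cdot i$ lies stochastically between $Y-1$ and $Y+1$. Steps 2 and 4 and a union bound show that w.o.p.
$$|u(x,L)-p\cdot x-\mu(L)|\le2L^{0.96}\qquad\text{on }B_R. \tag{14}$$

So there are deterministic integers $n_\pm=\mu(L)+O(L^{0.96})$, with $n_+\ge0$, such that w.o.p.
$$p\cdot x+n_-+1\le u(x,L)\le p\cdot x+n_+\qquad\text{on }B_R.$$
For $0\le s\le L$, local comparison then gives
$$u_{p\cdot x+n_-}(0,s)-1\le u(0,L+s)\le u_{p\cdot x+n_+}(0,s)+1.$$
Taking expectations, we obtain for all large $L$ and all $0\le s\le L$
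$$|\mu(L+s)-\mu(L)-\mu(s)|\le CL^{0.96}. \tag{15}$$

The case $s=L$ shows that $a(t)=\lim_k2^{-k}\mu(2^kt)$ exists, and that $|\mu(t)-a(t)|\le Ct^{0.96}$ for large $t$. By (15), $a$ is additive. It is also nondecreasing, so $a(t)=vt$ for some $v$. Proposition 14 gives $v>0$.

Now (14) gives the stated probability bound. Borel–Cantelli along integer times, together with monotonicity in $t$, gives almost sure locally uniform convergence of $u(x,t)/t$ to $v$. This proves **Theorem 2(2)** and completes the proof of both theorems. ∎
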